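\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\glob}{\mathrm{glob}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\trip}{\mathrm{trip}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Haar testing for arbitrary measures}
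\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for \emph{arbitrary} locally finite measures $\sigma$ and $\omega$ on $\R^n$, every $0\le\lambda<n$ and any one dyadic grid $\cD$, the $L^2(\sigma)\to L^2(\omega)$ norm of the $\lambda$-fractional vector Riesz transform satisfies
\[
\fN\approx\fH^{\cD,\glob}(\sigma,\omega)+\fH^{\cD,\glob}(\omega,\sigma)+\cA
\approx\fH^{\loc}(\sigma,\omega)+\fH^{\loc}(\omega,\sigma).
\]
Here $\fH^{\cD,\glob}$ is the global Haar testing characteristic on $\cD$, $\cA$ is the tailed Muckenhoupt characteristic, and $\fH^{\loc}$ is the local Haar testing characteristic over all grids, in which the normalized constant counts as a wavelet when the measure is finite. With global testing, the same holds for all smooth everywhere elliptic kernels.

The term $\cA$ cannot be omitted, even if the Haar systems are bases and finitely many grids are tested. For doubling measures it can be omitted, for every smooth Stein elliptic operator, and for Alpert as well as Haar wavelets. These results answer questions of Alexis, Luna-Garcia and Sawyer, who treated Riesz transforms with $\lambda\neq1$ and doubling measures.
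\end{abstract}
\maketitle
\tableofcontents

\section{Introduction: Haar testing without doubling}

An infinite matrix whose rows and columns are uniformly in $\ell^2$ need not be bounded. So in general the norm of an operator between Hilbert spaces cannot be read off from the action of the operator and its adjoint on prescribed orthonormal bases. Alexis, Luna-Garcia and Sawyer \cite{AlLuSa} found a natural setting in which it can. Their \emph{$Th$ theorem} says that if $\sigma$ and $\omega$ are doubling and $\lambda\ne1$, then the norm of the vector Riesz transform $\mathbf R^{\lambda,n}$ from $L^2(\sigma)$ to $L^2(\omega)$ is controlled by testing on the weighted Haar wavelets of one dyadic grid. They left the following questions open.

\begin{description}
\item[Question 1] For arbitrary measures, does Haar testing on one grid control the norm?
\item[Question 2] For arbitrary measures, does Haar testing on all grids control the norm?
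\item[Question 3] For doubling measures, do their results extend to all Stein elliptic operators?
\end{description}
The first two were open even for the Hilbert transform.

We answer all three. Our main result, Theorem \ref{main}, is a $Th$ theorem on one grid for arbitrary measures and all smooth Calder\'on-Zygmund operators. It contains one further term, the tailed Muckenhoupt characteristic, which is itself controlled by the norm for everywhere elliptic operators such as $\mathbf R^{\lambda,n}$. Theorem \ref{allgrids} removes this term when all grids are tested, so the answer to Question 2 is yes, provided that the constant function is tested when a measure is finite. Theorem \ref{onegrid} shows that the answer to Question 3 is yes and the answer to Question 1 is no.

A $Th$ theorem implies a $T1$ theorem, in which one tests on indicators of cubes, and we recall what is known about these. For the Hilbert transform the two weight $T1$ theorem is due to Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LaSaShUr}, Lacey \cite{Lac} and Hyt\"onen \cite{Hyt}. The argument of \cite{AlLuSa} rests on a $T1$ theorem for Riesz transforms under geometric assumptions on the measures \cite{LaWi}. Recently Li, Shen, Volberg and Wick \cite{LiShVoWi} proved the $T1$ theorem for $\mathbf R^{0,n}$ and arbitrary measures, and they also discuss fractional orders; see \cite{LiSaShWi} for $L^p$. These theorems test over all cubes. For doubling measures one passes to a single grid by approximation \cite[Proposition 5]{AlLuSa}, but a general measure may concentrate near the faces of a cube, and then the approximation fails. We therefore prove in Section \ref{sec:T1} a $T1$ theorem that tests on one grid only. For a single non-doubling measure of power growth, testing on countably many cubes was studied by Villarroya \cite{Vil}.

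Several devices used below appear in \cite{LiShVoWi}: the off-diagonal Muckenhoupt characteristic, the Hardy estimate of Lemma \ref{hardy}, the comparison of a cube with its suitably weighted ancestors, and the use of higher order cancellation (which goes back to \cite{RaSaWi,Saw}) followed by an induction that deals with polynomials nearly vanishing on the support of a measure. Their induction is on the dimension of semialgebraic sets and uses the normal component of the Riesz kernel. Ours is on the dimension of a vector space and uses no structure of the kernel. No earlier $T1$ theorem is used in our proofs.

\section{Preliminaries: operators, Haar wavelets and Muckenhoupt conditions}

\subsection{The operators}

Fix $0\le\lambda<n$ and put $d=n-\lambda$ and $M=2n+2$. A smooth $\lambda$-fractional Calder\'on-Zygmund operator $T$ is given by a kernel $K$, with values in a finite dimensional Euclidean space, such that
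\[
|\nabla_x^mK(x,y)|+|\nabla_y^mK(x,y)|\le C_{\mathrm{CZ}}|x-y|^{-d-m},\qquad x\neq y,\quad 0\le m\le M+1 .
\]
Fix a smooth $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. The truncations of $T$ are
\[
Tf(x)=\int\chi\Big(\frac{|x-y|}{r_0}\Big)\chi\Big(\frac{r_1}{|x-y|}\Big)K(x,y)f(y)\,d\sigma(y),\qquad 0<r_0<r_1<\infty .
\]
The norm $\fN$ from $L^2(\sigma)$ to $L^2(\omega)$, and every testing characteristic below, is a supremum over truncations. Our upper bounds for $\fN$ are proved for one truncation at a time, with uniform constants. The measures $\sigma,\omega$ are locally finite positive Borel measures, and they may have common atoms. An unadorned norm is that of $L^2(\sigma)$ or $L^2(\omega)$.

We call $T$ \emph{everywhere elliptic} if $|K(x,y)|\ge c|x-y|^{-d}$ for all $x\ne y$, and \emph{Stein elliptic} if this holds for $y=x+t\mathbf v$, $t>0$, with a fixed unit vector $\mathbf v$. The Hilbert, Cauchy and Beurling transforms are everywhere elliptic. So is $\mathbf R^{\lambda,n}$, whose kernel is $(x-y)/|x-y|^{d+1}$. Implicit constants depend only on $n$, $\lambda$, $\chi$ and the data of the kernel, unless we say otherwise.

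Cubes are axis-parallel products of intervals $[a,b)$, with center $c_I$ and sidelength $\ell(I)$. The gradient bound gives a constant $\Lambda$ with the following property. If the ellipticity bound holds at $(x_0,c_I)$ and $|x_0-c_I|\ge\Lambda\ell(I)$, then
\begin{equation}\label{lower}
\Big|\int_IK(x,y)\,d\sigma(y)\Big|\gtrsim\frac{\sigma(I)}{|x_0-c_I|^{d}}\qquad\text{for }|x-x_0|\le\ell(I).
\end{equation}

\subsection{Haar wavelets and testing characteristics}

As in \cite{AlLuSa}, the sidelengths in a dyadic grid are powers of two. We write $\wh I$ for the parent of $I$ and $I^{(k)}$ for its $k$th ancestor. A Haar wavelet $h_I$ on $I$ is a unit vector of $L^2(\sigma)$ that is supported in $I$, is constant on the children of $I$, and has mean zero. If $E$ is a union of children of $I$ and $\sigma(E)>0$, then
\begin{equation}\label{haar}
\frac{\one_E}{\sigma(E)}-\frac{\one_I}{\sigma(I)}\ \text{ is zero or equals }c\,h_I\text{ with }|c|\le\sigma(E)^{-1/2}.
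\end{equation}
For a dyadic grid $\cD$ define
\begin{align*}
\fH^{\cD,\glob}(\sigma,\omega)&=\sup_{I\in\cD}\sup_{h_I}\|Th_I\|,&
\fH^{\cD,\loc}(\sigma,\omega)&=\sup_{I\in\cD}\sup_{h_I}\|\one_ITh_I\|,\\
\fT^{\cD,\glob}(\sigma,\omega)&=\sup_{I\in\cD}\frac{\|T\one_I\|}{\sqrt{\sigma(I)}},&
\fT^{\cD,\trip}(\sigma,\omega)&=\sup_{I\in\cD}\frac{\|\one_{3I}T\one_I\|}{\sqrt{\sigma(I)}},
\end{align*}
omitting null cubes. The same symbols with arguments $(\omega,\sigma)$ refer to the adjoint.

Let $\fH^{\glob}$ and $\fH^{\loc}$ be the suprema of $\fH^{\cD,\glob}$ and $\fH^{\cD,\loc}$ over all grids, with one convention: if $0<\sigma(\R^n)<\infty$, the constant $\sigma(\R^n)^{-1/2}$ is included, as a Haar wavelet on the ``cube'' $\R^n$. Without it the wavelets of a finite measure do not span $L^2(\sigma)$, and a point mass has no wavelets at all.

\subsection{Muckenhoupt characteristics}

The tailed and the off-diagonal characteristics are
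\begin{gather*}
\cA^2=\sup_Q\Big(\sigma(Q)\int_{(3Q)^c}\frac{d\omega(x)}{|x-c_Q|^{2d}}+\omega(Q)\int_{(3Q)^c}\frac{d\sigma(y)}{|y-c_Q|^{2d}}\Big),\\
A^2=\sup_Q\ \ell(Q)^{-2d}\,(\omega\times\sigma)\{(x,y)\in Q\times Q:x\ne y\}.
\end{gather*}
If there are no common atoms, $A$ is the classical characteristic $A_2^\lambda$. Put $\omega^\circ(E)=\inf_z\omega(E\setminus\{z\})$. This set function is monotone and superadditive. For disjoint $E,F\subset Q$ we have
\begin{equation}\label{Ause}
\sigma(E)\omega(F)\le A^2\ell(Q)^{2d}\qquad\text{and}\qquad\sigma(Q)\omega^\circ(Q)\le A^2\ell(Q)^{2d}.
\end{equation}
If $A<\infty$, then each truncation is bounded: tile $\R^n$ by cubes $Q$ of side $r_1$ and use the Hilbert-Schmidt norm on each $Q\times3Q$. This justifies the absorption arguments below.

\begin{lemma}\label{sep}
Suppose $\sigma(E)\omega(F)\le a^2\ell(Q)^{2d}$ whenever $E,F\subset Q$ and $\operatorname{dist}(E,F)\ge\ell(Q)/8$. Then $A\lesssim a$. In particular $A\lesssim\cA$.
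\end{lemma}

\begin{proof}
Divide $Q$ into $8^n$ equal cubes. Let $I$ have the largest $\sigma$-measure among them, and $J$ the largest $\omega$-measure. If $J\not\subset3I$, then $\sigma(Q)\omega(Q)\lesssim a^2\ell(Q)^{2d}$. Otherwise $Q\cap(3I\cup3J)$ lies in a cube $Q_1\subset Q$ of half the sidelength. The measure of $(Q\times Q)\setminus(Q_1\times Q_1)$ is then at most
\[
8^n\sigma(I)\omega(Q\setminus3I)+8^n\sigma(Q\setminus3J)\omega(J)\lesssim a^2\ell(Q)^{2d}.
\]
Repeat this with $Q_1$. The bounds form a geometric series, and if the process never stops, $\bigcap_i Q_i\times Q_i$ lies in the diagonal. For the last assertion, cover $E$ by boundedly many cubes whose triples miss $F$.
\end{proof}

For $\lambda=0$ the next lemma is essentially \cite[Lemma 2.2]{LiShVoWi}.

\begin{lemma}\label{hardy}
For each $z\in\R^n$, the kernel $\one_{\{x\ne y\}}\max(|x-z|,|y-z|)^{-d}$ defines an operator from $L^2(\sigma)$ to $L^2(\omega)$ of norm $\lesssim\cA$.
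\end{lemma}

\begin{proof}
Hardy's inequality for general measures \cite{Muc,Hyt} says that $h\mapsto\int_{[0,t)}h\,d\mu$ maps $L^2(\mu)$ to $L^2(\nu)$ with norm $\lesssim\sup_{r\ge0}(\mu[0,r]\,\nu(r,\infty))^{1/2}$. Applied in the radial variables, it bounds the parts where $|x-z|>3\sqrt n|y-z|$ or $|y-z|>3\sqrt n|x-z|$ by $C\cA$. In the remaining part each dyadic annulus about $z$ interacts with boundedly many others, and each block has Hilbert-Schmidt norm $\lesssim A$.
\end{proof}

\section{Main results: Haar wavelets}

In the following statements $T$ is a smooth $\lambda$-fractional Calder\'on-Zygmund operator, $0\le\lambda<n$, and $\cD$ is any dyadic grid.

\begin{theorem}\label{main}
For all locally finite measures $\sigma$ and $\omega$,
\[
\fN\lesssim\fH^{\cD,\glob}(\sigma,\omega)+\fH^{\cD,\glob}(\omega,\sigma)+\cA .
\]
If $T$ is everywhere elliptic, the two sides are comparable.
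\end{theorem}

\begin{theorem}\label{allgrids}
If $T$ is everywhere elliptic, then for all locally finite measures $\sigma$ and $\omega$,
\[
\fN\approx\fH^{\glob}(\sigma,\omega)+\fH^{\glob}(\omega,\sigma).
\]
If $T=\mathbf R^{\lambda,n}$, then also $\fN\approx\fH^{\loc}(\sigma,\omega)+\fH^{\loc}(\omega,\sigma)$.
\end{theorem}

Call $\sigma$ \emph{reverse doubling on} $\cD$ if $\sigma(I)\le C2^{-\gamma k}\sigma(I^{(k)})$ for some $C,\gamma>0$ and all $I\in\cD$, $k\ge0$. Doubling measures have this property on every grid.

\begin{theorem}\label{onegrid}
\begin{enumerate}
\item Suppose that $T$ is Stein elliptic and $\sigma,\omega$ are doubling, or that $T$ is everywhere elliptic and $\sigma,\omega$ are reverse doubling on $\cD$. Then
\[
\fN\approx\fH^{\cD,\glob}(\sigma,\omega)+\fH^{\cD,\glob}(\omega,\sigma),
\]
with constants that also depend on the doubling or reverse doubling constants.
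\item Let $T$ be Stein elliptic, and let finitely many dyadic grids be given. There are $\sigma,\omega$ with $\fN=\infty$ such that, on each of the grids, the Haar wavelets form orthonormal bases of $L^2(\sigma)$ and $L^2(\omega)$ and both global Haar testing characteristics are finite.
\end{enumerate}
\end{theorem}

The positive statements rest on the next three results. The first is proved in Section \ref{sec:T1}. The other two pass from Haar wavelets to indicators.

\begin{theorem}\label{T1}
For all locally finite $\sigma,\omega$ and each truncation of $T$,
\[
\fN\lesssim\fT^{\cD,\trip}(\sigma,\omega)+\fT^{\cD,\trip}(\omega,\sigma)+A .
\]
\end{theorem}

\begin{proposition}\label{chain}
For all locally finite $\sigma,\omega$ we have $\fT^{\cD,\glob}(\sigma,\omega)\lesssim\fH^{\cD,\glob}(\sigma,\omega)+\cA$.
\end{proposition}

\begin{proposition}\label{decomp}
Let $0<\delta<1/2$, and let $I$ be a cube whose sidelength is a power of two. For any locally finite $\sigma$ we can write $\one_I=\sum_ic_ih_i+e$ in $L^2(\sigma)$, where each $h_i$ is a Haar wavelet on a cube containing $I$, the function $e$ vanishes on $\delta^{-1}I$, and
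\[
\sum_i|c_i|\le C_\delta\sqrt{\sigma(I)},\qquad\|e\|\le\delta\sqrt{\sigma(I)},\qquad\int\frac{|e(y)|}{|y-c_I|^d}\,d\sigma(y)\le\delta\frac{\sigma(I)}{\ell(I)^d}.
\]
The constant $C_\delta$ depends only on $\delta$, $n$ and $d$.
\end{proposition}

\subsection{One grid: following the heaviest child}

\begin{proof}[Proof of Proposition \ref{chain}]
Assume $\cA<\infty$ and fix a truncation. Write $\fT$ and $\fH$ for its two characteristics, which are finite. Let $Q\in\cD$ with $\sigma(Q)>0$. Put $P_0=Q$, let $P_{k+1}$ be a child of $P_k$ of largest $\sigma$-measure, and put $E_k=P_k\setminus P_{k+1}$. Let $z$ be the common point of the closures of the $P_k$. We first claim that for finite sums
\begin{equation}\label{orth}
\Big\|T\sum_kc_k\one_{E_k}\Big\|^2\lesssim\sum_kc_k^2\big(\|T\one_{E_k}\|^2+\cA^2\sigma(E_k)\big).
\end{equation}
Let $T'$ be the part of $T$ where $|x-y|<|y-z|/2$. By Lemma \ref{hardy}, $\|T-T'\|\lesssim\cA$. Fix $x$ and put $r=|x-z|$. If $T'\one_{E_k}(x)\ne0$, then $E_k$ contains a point $y$ with $|x-y|<r$ and $|y-z|>2r/3$. The child of $P_k$ containing $y$ then has sidelength $\gtrsim r$ and meets $B(x,r)$. These children are disjoint for different $k$, so there are boundedly many such $k$. This proves \eqref{orth}.

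Fix a small $\eta>0$. Call $k$ \emph{large} if $\sigma(E_k)>\eta\sigma(P_k)$, and \emph{small} otherwise. For small $k$, \eqref{haar} gives
\begin{equation}\label{small}
\|T\one_{E_k}\|\le(\fH+\sqrt\eta\,\fT)\sqrt{\sigma(E_k)}.
\end{equation}
Put $\gamma_0=1$. Let $\gamma_{k+1}=\gamma_k$ for small $k$, and $\gamma_{k+1}=\gamma_k\sigma(P_k)/\sigma(P_{k+1})\le2^n\gamma_k$ for large $k$. For small $k$ the difference $\gamma_k\one_{P_k}-\gamma_{k+1}\one_{P_{k+1}}$ equals $\gamma_k\one_{E_k}$. For large $k$ it is a multiple of a Haar wavelet, of norm $\lesssim\gamma_k\sqrt{\sigma(Q)}$. Suppose at most $12^n$ of the indices $k<m$ are large. Then $\gamma_m\lesssim1$, and telescoping with \eqref{orth} and \eqref{small} gives
\begin{equation}\label{rel}
\|T\one_Q-\gamma_mT\one_{P_m}\|\lesssim(\fH+\cA+\sqrt\eta\,\fT)\sqrt{\sigma(Q)},
\end{equation}
with a constant independent of $\eta$.

Suppose first that there are fewer than $12^n$ large indices in all. Let $m\to\infty$ in \eqref{rel} and use Fatou's lemma. Since $\bigcap_mP_m\subset\{z\}$ and $\|T\one_{\{z\}}\|\lesssim\cA\sqrt{\sigma\{z\}}$ by Lemma \ref{hardy}, the right side of \eqref{rel} bounds $\|T\one_Q\|$.

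Otherwise choose $m$ so that exactly $12^n$ indices $k<m$ are large, and put $P=P_m$. The sets $E_k$, $k<m$, are disjoint unions of dyadic cubes of sidelength $\ell(P)$, so at most $11^n$ of them meet $9P$. Pick a large $k<m$ with $E_k\cap9P=\emptyset$. The size of the kernel and Cauchy-Schwarz give
\[
\|\one_{(3P)^c}T\one_P\|\lesssim\cA\sqrt{\sigma(P)},\qquad\|\one_{3P}T\one_{E_k}\|\lesssim\cA\sqrt{\sigma(E_k)}.
\]
Since $k$ is large, the second bound and \eqref{haar} give $\|\one_{3P}T\one_{P_k}\|\lesssim\eta^{-1/2}(\fH+\cA)\sqrt{\sigma(Q)}$. Now use \eqref{rel} with index $m$ outside $3P$, and with index $k$ on $3P$.

In both cases
\[
\|T\one_Q\|\le C\big(\eta^{-1/2}(\fH+\cA)+\sqrt\eta\,\fT\big)\sqrt{\sigma(Q)}.
\]
Take the supremum over $Q$ and choose $\eta$ with $C\sqrt\eta=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound follows from Theorem \ref{T1}, Proposition \ref{chain} and Lemma \ref{sep}. Conversely, the Haar characteristics are at most $\fN$. If $T$ is everywhere elliptic, divide a cube $Q$ into boundedly many cubes $I$ so small that $|x-c_I|\ge\Lambda\ell(I)$ for $x\notin3Q$. Then \eqref{lower}, its dual and Fatou's lemma give $\cA\lesssim\fN$.
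\end{proof}

\subsection{All grids: wavelets centered at the vertices of a cube}

Telescoping \eqref{haar} along the ancestors of $I$ is efficient only when their measures grow quickly. When they grow slowly, we use instead very large wavelets centered at the vertices of $I$.

\begin{proof}[Proof of Proposition \ref{decomp}]
Assume $\sigma(I)>0$ and fix a large integer $L$. Put $I_0=I$, and let $I_{k+1}\supset3I_k$ be a cube having $I_k$ as a dyadic grandchild. Then $3^kI\subset I_k$. Let $m\le\infty$ be the first index with $\sigma(I_m)>2\sigma(I)$. We claim that
\begin{equation}\label{step}
\one_I=H+e_0+\gamma\one_{I_m},
\end{equation}
with the last term absent if $m=\infty$, where
\begin{itemize}
\item $H$ is a combination of Haar wavelets on cubes containing $I$, whose coefficients have absolute sum at most $C_L\sqrt{\sigma(I)}$;
\item $|e_0|\lesssim1$, $e_0$ vanishes on $3^LI$, and $\sigma\{e_0\ne0\}\le\sigma(I)/L$;
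\item $|\gamma|\sigma(I_m)\le(1+2^n/L)\sigma(I)$.
\end{itemize}
For $k<m<\infty$, telescoping \eqref{haar} shows that
\begin{equation}\label{tele}
\one_{I_k}-\frac{\sigma(I_k)}{\sigma(I_m)}\one_{I_m}
\end{equation}
is a combination of such wavelets, with coefficient sum at most $2(m-k)\sqrt{\sigma(I_k)}$. If $m\le2L$, the case $k=0$ proves \eqref{step}.

If $2L<m<\infty$, then $\sigma(I_{m-1}\setminus I)\le\sigma(I)$, so some $k$ with $m-L-1\le k\le m-2$ has $\sigma(I_{k+1}\setminus I_k)\le\sigma(I)/L$. If $m=\infty$, then $\sigma(\R^n)\le2\sigma(I)$, and we choose $k\ge L$ with $\sigma(\R^n\setminus I_k)\le\sigma(I)/L$. In both cases $k\ge L$. For each vertex $v$ of $I$ put
\[
Q_v=v+[-\ell(I_k),\ell(I_k))^n,\qquad O_v=v+[0,\ell(I_k))^n,\qquad p_v=\frac{\sigma(O_v)}{\sigma(Q_v)}.
\]
Then $O_v$ is a child of $Q_v$, and $I_k\subset Q_v\subset I_{k+1}$. Expanding $\one_I(y)=\prod_i(\one_{\{y_i\ge a_i\}}-\one_{\{y_i\ge b_i\}})$ gives signs $\epsilon_v$ such that $\one_I=\sum_v\epsilon_v\one_{O_v}$ on $I_k$. Put
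\[
H'=\sum_v\epsilon_v(\one_{O_v}-p_v\one_{Q_v}),\qquad p=\sum_v\epsilon_vp_v .
\]
By \eqref{haar}, $H'$ is a combination of Haar wavelets with coefficient sum $\lesssim\sqrt{\sigma(I)}$. Moreover $|p|,|H'|\le2^n$ and
\[
\one_I=H'+p\one_{I_k}-H'\one_{I_{k+1}\setminus I_k}.
\]
Integrating gives $|p|\sigma(I_k)\le(1+2^n/L)\sigma(I)$. If $m<\infty$, apply \eqref{tele} to the middle term. If $m=\infty$, write that term as the constant $p$ minus $p\one_{\R^n\setminus I_k}$. This proves \eqref{step}.

Now apply \eqref{step} to $I_m$, and continue. We obtain cubes $I=J_0,J_1,\dots$ with $J_i\supset3^iI$ and $\sigma(J_i)\ge2^i\sigma(I)$. The coefficient $\Gamma_i$ of $\one_{J_i}$ satisfies
\[
|\Gamma_i|\sigma(J_i)\le(1+2^n/L)^i\sigma(I),\qquad|\Gamma_i|\sqrt{\sigma(J_i)}\le(1+2^n/L)^i2^{-i/2}\sqrt{\sigma(I)}.
\]
The $i$th error vanishes on $3^{L+i}I$. Its $L^2(\sigma)$ norm is $\lesssim L^{-1/2}|\Gamma_i|\sqrt{\sigma(J_i)}$, and its $L^1(\sigma)$ norm is $\lesssim L^{-1}|\Gamma_i|\sigma(J_i)$. For $L$ large in terms of $\delta,n,d$, summing the geometric series gives all the assertions.
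\end{proof}

\begin{proof}[Proof of Theorem \ref{allgrids}]
Only the upper bounds for $\fN$ need proof. A truncated kernel lies in $L^2(\sigma)$ for each fixed $x$, so $T$ may be applied termwise to the series of Proposition \ref{decomp}. Thus
\begin{equation}\label{usedec}
\|T(\one_I-e)\|\le C_\delta\,\fH^{\glob}(\sigma,\omega)\sqrt{\sigma(I)},\qquad|Te|\lesssim\delta\frac{\sigma(I)}{\ell(I)^d}\ \text{ on }(2\delta)^{-1}I.
\end{equation}
Let $E,F\subset Q$ be as in Lemma \ref{sep}. Cover $E$ by boundedly many cubes $I$ whose sidelength is a power of two, comparable to $\ell(Q)$ but so small that \eqref{lower} applies at all points of $F$. For a suitable truncation we get $|T\one_I|\gtrsim\sigma(I)\ell(I)^{-d}$ on $F$. If $\delta$ is small, $|T(\one_I-e)|$ has the same lower bound there. Hence $\sigma(I)\omega(F)\lesssim\fH^{\glob}(\sigma,\omega)^2\ell(I)^{2d}$, and Lemma \ref{sep} gives $A\lesssim\fH^{\glob}(\sigma,\omega)$.

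We may therefore assume that each truncation has finite norm $\fN$. By \eqref{usedec} it satisfies
\begin{equation}\label{absorb}
\fT^{\cD,\trip}(\sigma,\omega)\le C_\delta\,\fH^{\glob}(\sigma,\omega)+C\delta\,\fN,
\end{equation}
and the dual estimate holds as well. Insert these in Theorem \ref{T1} and take $\delta$ small.

Now let $T=\mathbf R^{\lambda,n}$. A cube $I$ has $2^n$ possible parents $I'$, and they cover $3I$. For each of them, combine \eqref{haar} with Proposition \ref{decomp} for $I'$. All the resulting wavelets are on cubes containing $I'$. So there is a function $e'$ with $\|e'\|\le\delta\sqrt{\sigma(I)}$ and
\[
\|\one_{I'}T(\one_I-e')\|\le C_\delta\,\fH^{\loc}(\sigma,\omega)\sqrt{\sigma(I)},\qquad|Te'|\lesssim\delta\frac{\sigma(I)}{\ell(I)^d}\ \text{ on }I'.
\]
This gives \eqref{absorb} with $\fH^{\loc}$, and it remains to bound $A$. If $x\in3I\setminus2I$, then some coordinate of $x-y$ has constant sign and modulus at least $\ell(I)/2$ for $y\in I$. So $|T\one_I(x)|\gtrsim\sigma(I)\ell(I)^{-d}$ for a suitable truncation, and as before
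\[
\sigma(I)\,\omega(3I\setminus2I)\lesssim\fH^{\loc}(\sigma,\omega)^2\ell(I)^{2d}.
\]
Given $x\neq y$, choose a power of two $\ell$ with $0.7\ell\le|x-y|_\infty<1.4\ell$. Let $I$ have sidelength $\ell$ and center on the ray from $x$ through $y$, with $|x-c_I|_\infty=1.1\ell$. Then $B(y,\ell/20)\subset I$ and $B(x,\ell/20)\subset3I\setminus2I$. Cutting the sets $E,F$ of Lemma \ref{sep} into boundedly many small pieces, we conclude that $A\lesssim\fH^{\loc}(\sigma,\omega)$.
\end{proof}

\subsection{One grid without the Muckenhoupt term}

\begin{proof}[Proof of Theorem \ref{onegrid}]
(1) If $\sigma$ is reverse doubling on $\cD$ and $\sigma(I)>0$, then
\[
\one_I=\sigma(I)\sum_{k\ge0}\Big(\frac{\one_{I^{(k)}}}{\sigma(I^{(k)})}-\frac{\one_{I^{(k+1)}}}{\sigma(I^{(k+1)})}\Big)\quad\text{in }L^2(\sigma).
\]
By \eqref{haar}, this writes $\one_I$ as a series of Haar wavelets with coefficients $\lesssim2^{-\gamma k/2}\sqrt{\sigma(I)}$. Hence $\fT^{\cD,\glob}\lesssim\fH^{\cD,\glob}$. By Theorem \ref{T1} it remains to see that
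\begin{equation}\label{AT}
A\lesssim\fT^{\cD,\glob}(\sigma,\omega).
\end{equation}
If $T$ is everywhere elliptic, cover the set $E$ of Lemma \ref{sep} by boundedly many small cubes of $\cD$ and use \eqref{lower}. If $T$ is Stein elliptic, use \eqref{lower} with $I\in\cD$ and $x_0=c_I-\Lambda\ell(I)\mathbf v$. This gives $\sigma(I)\,\omega(B(x_0,\ell(I)))\lesssim\fT^{\cD,\glob}(\sigma,\omega)^2\ell(I)^{2d}$, and \eqref{AT} follows by doubling.

(2) We define masses $s_j\ge1$, with partial sums $S_j$, and numbers $b_j\ge1$. Along a sequence $2\le j_1<j_2<\cdots$ put $s_{j_m}=mS_{j_m-1}$ and $b_{j_m}=\sqrt m$. For all other $j$ put $s_j=b_j=1$. Choose each $j_m$ so large that $\sum_{j<j_m}b_j^2s_j\le2S_{j_m-1}$. Put
\[
y_j=t_j(1,\dots,1),\qquad x_j=y_j-(s_j/b_j)^{1/d}\,\mathbf v,\qquad\sigma=\sum_js_j\delta_{y_j},\qquad\omega=\sum_js_j\delta_{x_j}.
\]
In the bases of normalized indicators of atoms, $K$ has the matrix $\sqrt{s_is_j}\,K(x_i,y_j)$. Its diagonal entries have size $\approx b_j$, so $\fN=\infty$. If $t_j$ increases fast enough, the off-diagonal part of every truncation has Hilbert-Schmidt norm at most $1$.

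In a dyadic grid, the union of the ancestors of a cube is a product of lines and half-lines. There are finitely many such unions, and one of them contains an orthant $(t,\infty)^n$. We may thus assume that for each $k$, each given grid has a cube $R_k$ containing all $x_j,y_j$ with $j<k$. Choose $t_k$ so large that the distance from $\{x_k,y_k\}$ to these points exceeds the diameter of $R_k$, for each grid. Then a dyadic cube that contains $y_k$ and an earlier $y_j$ has $R_k$ inside one of its children. Consequently, if $\mathbf e_j=s_j^{-1/2}\one_{\{y_j\}}$, the Haar wavelets of $\sigma$ on each grid are, up to sign, exactly
\[
h_k=\sqrt{\frac{S_{k-1}}{S_k}}\,\mathbf e_k-\sqrt{\frac{s_k}{S_kS_{k-1}}}\sum_{j<k}\sqrt{s_j}\,\mathbf e_j,\qquad k\ge2 .
\]
A function orthogonal to all of them is constant, and hence zero because $S_k\to\infty$. So they form an orthonormal basis. Finally,
\[
\|Th_k\|^2\lesssim1+b_k^2\frac{S_{k-1}}{S_k}+\frac{s_k}{S_k}\cdot\frac{\sum_{j<k}b_j^2s_j}{S_{k-1}}.
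\]
The second term is at most $1$. The third is at most $2$ if $k$ is one of the $j_m$, and otherwise it is at most $S_k^{-1}\max_{j<k}b_j^2\le1$. The same argument applies to $\omega$ and the adjoint.
\end{proof}

\section{Cube testing on one grid: the proof of Theorem \ref{T1}}\label{sec:T1}

Fix one scalar component of one truncation. Call it $T$, and call its kernel $K$. We may assume $A<\infty$, so that $\fN<\infty$. Put $\|\varphi\|_{\Lip(Q)}=\sup_{3Q}(|\varphi|+\ell(Q)|\nabla\varphi|)$. Let $\fB$ be the best constant in
\[
\|\one_QT(\varphi\one_{3Q})\|\le\fB\,\|\varphi\|_{\Lip(Q)}\sqrt{\sigma(3Q)}
\]
over all cubes $Q$ and smooth $\varphi$, and let $\fB^*$ be the dual constant. These constants do not refer to a grid, but they are controlled by any one grid: for $0<\epsilon<1/2$,
\begin{equation}\label{bump}
\fB\le C_\epsilon\big(\fT^{\cD,\trip}(\sigma,\omega)+A\big)+C\epsilon\,\fN .
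\end{equation}
Indeed, let $\|\varphi\|_{\Lip(Q)}=1$. Let $U\subset3Q$ be the union of the cubes $I\in\cD$ that meet $2Q$ and have sidelength in $(\epsilon\ell(Q)/2,\epsilon\ell(Q)]$. Replacing $\varphi\one_U$ by $\sum_I\varphi(c_I)\one_I$ costs $C\epsilon\fN\sqrt{\sigma(3Q)}$. Each $\one_{3I}T\one_I$ is bounded by testing. The terms $\one_{Q\setminus3I}T\one_I$ and $\one_QT(\varphi\one_{3Q\setminus U})$ are bounded by the size of the kernel and \eqref{Ause}.

By \eqref{bump} and absorption, it suffices to prove $\fN\lesssim A+\fB+\fB^*$. Multiplying $\sigma$ by a constant, we assume from now on that
\[
A+\fB+\fB^*\le1 .
\]
We fix bounded, compactly supported, real $f$ and $g$, and prove that $|\langle Tf,g\rangle_\omega|\lesssim\|f\|\|g\|$.

\subsection{Reduction to a paraproduct}

We use an auxiliary grid $\cG=\bigcup_j\cG_j$, where $\cG_j$ is a translate of the standard tiling by cubes of sidelength $2^j$. The sets
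\[
N_j=\bigcup_{Q\in\cG_j}Q\times3Q
\]
are symmetric and increase with $j$. Fix $j_0<j_1$, depending only on the truncation, such that $K$ vanishes on $N_{j_0}$ and outside $N_{j_1}$.

Averages $\langle\cdot\rangle_E$, conditional expectations $\E_j$ on $\cG_j$, and differences $\Delta_Q=\one_Q(\E_{j-1}-\E_j)$ for $Q\in\cG_j$ are taken with respect to $\sigma$ for functions in $L^2(\sigma)$, and with respect to $\omega$ for functions in $L^2(\omega)$. Averages over null sets are zero. For $Q\in\cG_j$ put
\[
u_Q=\langle f\rangle_{5Q},\qquad s_Q=s_Q(f)=\|\one_{5Q}(\E_{j-1}f-u_Q)\|,
\]
and define $v_Q$ and $s_Q(g)$ from $g$ in the same way. We choose $\cG$ by means of the random grids of Nazarov, Treil and Volberg \cite{NTV}.

\begin{lemma}\label{grid}
There is a grid $\cG$ with $\sum_{\ell(Q)\ge2^{j_0}}s_Q(f)^2\lesssim\|f\|^2$ and $\sum_{\ell(Q)\ge2^{j_0}}s_Q(g)^2\lesssim\|g\|^2$.
\end{lemma}

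\begin{proof}
Let $\cG_j$ be standard for $j<j_0$. Choose each coarser tiling uniformly at random among the $2^n$ possibilities. Writing a variance as a double sum gives
\[
\sum_{Q\in\cG_j}s_Q(f)^2\lesssim\sum_{\substack{P,P'\in\cG_{j-1}\\P'\subset19P}}\min(\sigma(P),\sigma(P'))\,|\langle f\rangle_P-\langle f\rangle_{P'}|^2 .
\]
Each summand depends only on $\cG_{j-1}$. Given $\cG_{j-1}$, the cubes $P,P'$ lie in one cube of $\cG_{j+4}$ with probability at least $2^{-n}$. When they do, the summand is at most $2\|\one_{P\cup P'}(\E_{j-1}f-\E_{j+4}f)\|^2$. So the expectation of the left side is at most a constant times that of $\|\E_{j-1}f-\E_{j+4}f\|^2$. Sum in $j$, do the same for $g$, and apply Markov's inequality.
\end{proof}

Let $(\phi_Q)_{Q\in\cG_j}$ be a smooth nonnegative partition of unity, with $\phi_Q$ supported in $3Q$ and $|\nabla\phi_Q|\lesssim2^{-j}$. Put $u_j=\sum_{Q\in\cG_j}u_Q\one_Q$ and $\wt u_j=\sum_{Q\in\cG_j}u_Q\phi_Q$, and define $v_j,\wt v_j$ likewise. For $Q\in\cG_j$ let $\bar s_Q$ be the sum of $s_{Q'}$ over those $Q'\in\cG_j\cup\cG_{j+1}$ with $Q\subset5Q'$. Lemma \ref{grid} also holds for $\bar s$.

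If $E\subset5Q'$ is a union of cubes of $\cG$ of sidelength $\ell(Q')/2$, then $\sqrt{\sigma(E)}\,|\langle f\rangle_E-u_{Q'}|\le s_{Q'}$. Hence, for $Q\in\cG_j$ and $i\in\{j,j+1\}$,
\begin{equation}\label{osc}
\begin{gathered}
\sqrt{\sigma(3Q)}\,\sup_Q\big(|u_i-\langle f\rangle_{3Q}|+|\wt u_i-\langle f\rangle_{3Q}|\big)\lesssim\bar s_Q(f),\\
\sqrt{\omega(Q)}\,\|\wt v_i-\langle g\rangle_Q\|_{\Lip(Q)}\lesssim\bar s_Q(g).
\end{gathered}
\end{equation}
The same holds with the roles of $(f,\sigma)$ and $(g,\omega)$ exchanged.

Write $B(N;F)=\iint_NK(x,y)F(x,y)\,d\sigma(y)\,d\omega(x)$. Since $\fB\le1$,
\begin{equation}\label{Buse}
|B(Q\times3Q;a(x)\varphi(y))|\le\|\one_Qa\|_{L^2(\omega)}\|\varphi\|_{\Lip(Q)}\sqrt{\sigma(3Q)}.
\end{equation}
In the next formulas $g,u_j,\wt u_j$ are evaluated at $x$, and $f,v_j,\wt v_j$ at $y$. Put
\[
F=gf,\qquad F_j=u_j(g-\wt v_j)+v_j(f-\wt u_j)+\wt u_j\wt v_j .
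\]
Summation by parts gives
\begin{equation}\label{parts}
\langle Tf,g\rangle_\omega=B(N_{j_1};F_{j_1})+\sum_{j=j_0}^{j_1-1}B(N_{j+1}\setminus N_j;F-F_{j+1})+\sum_{j=j_0}^{j_1-1}B(N_j;F_j-F_{j+1}).
\end{equation}
The first term is $\lesssim\|f\|\|g\|$ by \eqref{Buse} and its dual, because $|u_Q|\sqrt{\sigma(5Q)}\le\|\one_{5Q}f\|$ and similarly for $v_Q$.

For the second term we use the identity
\[
F-F_{j+1}=(f-u_{j+1})(g-v_{j+1})-(u_{j+1}-\wt u_{j+1})(v_{j+1}-\wt v_{j+1}).
\]
The set $N_{j+1}\setminus N_j$ is the union of the products $Q\times P$ with $P,Q\in\cG_j$ and $P\subset3\wh Q\setminus3Q$. For these, $\sigma(P)\omega(Q)\lesssim2^{2jd}$, and $|K|+2^j|\nabla K|\lesssim2^{-jd}$ on $Q\times P$. By \eqref{osc} the last product contributes $\lesssim\bar s_{\wh Q}(f)\bar s_{\wh P}(g)$. On $P$ write $f-u_{\wh Q}=\sum_{i\ge0}f_i$, where $f_0=\langle f\rangle_P-u_{\wh Q}$ and $f_i=\E_{j-i}f-\E_{j-i+1}f$ for $i\ge1$. Expand $g-v_{\wh P}=\sum_{i'\ge0}g_{i'}$ on $Q$ in the same way. The cancellation of the factor with the larger index gives
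\[
|B(Q\times P;g_{i'}f_i)|\lesssim2^{-\max(i,i')}\|\one_Pf_i\|\,\|\one_Qg_{i'}\|.
\]
Here $\|\one_Pf_0\|\le s_{\wh Q}(f)$ and $\|\one_Qg_0\|\le s_{\wh P}(g)$. Sum over $j,P,Q$ by Cauchy-Schwarz, and then over $i,i'$. The second term in \eqref{parts} is thus $\lesssim\|f\|\|g\|$.

For the third term write $Du=u_j-u_{j+1}$, and so on. Then
\[
F_j-F_{j+1}=\big[Du\,(g-\wt v_j)+(\wt u_j-u_{j+1})D\wt v\big]+\big[Dv\,(f-\wt u_j)+(\wt v_{j+1}-v_{j+1})D\wt u\big].
\]
On $Q\times3Q$ the first bracket equals
\[
Du\,(g-\langle g\rangle_Q)+Du\,(\langle g\rangle_Q-\wt v_j)+(\wt u_j-u_{j+1})D\wt v .
\]
By \eqref{osc} and \eqref{Buse}, the last two summands contribute $\lesssim\bar s_Q(f)\bar s_Q(g)$. The first contributes $(u_Q-u_{\wh Q})\langle\beta_Q,g\rangle_\omega$, where
\[
\beta_Q=\Pi_QT\one_{3Q},\qquad\Pi_Qh=\one_Q(h-\langle h\rangle_Q),\qquad\|\beta_Q\|^2\le\sigma(3Q).
\]
Note that $\Pi_Q$ is an orthogonal projection in $L^2(\omega)$. Since $N_j$ is symmetric, the second bracket is treated in the same way using the adjoint.

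Fix $Q_0\in\cG_{j_1}$ and let $\cT_0=\{Q\in\cG:Q\subset Q_0,\ \ell(Q)\ge2^{j_0}\}$. A \emph{tree with top} $S$ is a set $\cC\subset\cT_0$ of subcubes of $S$ that contains $S$ and, with each $Q$, all cubes between $Q$ and $S$. For a scalar sequence $u$ and a sequence of functions $\beta$ put
\[
\Phi_\cC(u,\beta)=\sum_{Q\in\cC}(u_Q-u_{\wh Q})\beta_Q,
\]
where from now on every scalar sequence takes the same value at $\wh{Q_0}$ as at $Q_0$. The cubes $Q_0$ are disjoint, so Theorem \ref{T1} will follow from
\begin{equation}\label{goal}
\|\Phi_{\cT_0}(u,\beta)\|^2\lesssim\sum_{Q\in\cT_0}s_Q^2 .
\end{equation}

\subsection{Carleson embedding on trees}

We may assume that $\sigma(5Q_0)$ and $\omega^\circ(5Q_0)$ are positive, since otherwise every $\beta_Q$ vanishes. For $Q\in\cT_0$ define the positive numbers
\[
W_Q=\max_{Q\subset R\subset Q_0}\Big(\frac{\ell(Q)}{\ell(R)}\Big)^M\sigma(5R),\qquad w_Q=\max_{Q\subset R\subset Q_0}\Big(\frac{\ell(Q)}{\ell(R)}\Big)^M\omega^\circ(5R),
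\]
with $R$ ranging over $\cT_0$. Call $Q,Q'\in\cT_0$ \emph{neighbors} if they have equal size and $5Q\cap5Q'\ne\emptyset$. In that case $5Q'\subset5Q^{(2)}$. It follows that $W_Q\approx W_{Q'}$ for neighbors. Also $2^{-M}W_{\wh Q}\le W_Q\le W_{\wh Q}$. Both facts hold for $w$ as well. Moreover
\begin{equation}\label{Ww}
W_Qw_Q\lesssim\ell(Q)^{2d},\qquad\sum_{Q\subset R,\ \ell(Q)=2^{-i}\ell(R)}w_Q\lesssim w_R .
\end{equation}
The first bound follows from $M\ge2d$ and \eqref{Ause}, applied to the fivefold dilate of the larger of the two maximizing cubes. For the second, use $w_Q\le2^{-iM}w_R+\sum_{k\le i}2^{-kM}\omega^\circ(5Q^{(k)})$ and $M>n$, and note that $\sum_P\omega^\circ(5P)\le5^n\omega^\circ(5R)$ when $P$ ranges over one generation in $R$.

Call $Q$ \emph{dominant} if $W_Q=\sigma(5Q)$. The cube $Q_0$ is dominant. Let $Q^*=Q^{(k(Q))}$ be the smallest dominant cube containing $Q$. Since $W_Q=\max(\sigma(5Q),2^{-M}W_{\wh Q})$,
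\begin{equation}\label{dom}
W_Q=\big(\ell(Q)/\ell(R)\big)^MW_R\qquad\text{for }Q\subset R\subset Q^*.
\end{equation}
A nonnegative sequence $a$ on a tree $\cC$ is \emph{$W$-Carleson} if $\sum_{Q\in\cC,\,Q\subset R}a_Q\lesssim W_R$ for all $R\in\cC$.

\begin{lemma}\label{emb}
Let $\cC$ be a tree with top $S$, and let $a\ge0$. Suppose either that \textup{(i)} $\sum_{Q\in\cC,\,Q\subset R}a_Q\lesssim\sigma(3R)$ for all $R\in\cC$, or that \textup{(ii)} $a$ is $W$-Carleson and supported on dominant cubes. Then
\[
\sum_{Q\in\cC}a_Q|u_Q-u_S|^2\lesssim\sum_{Q\in\cC}s_Q^2 .
\]
\end{lemma}

\begin{proof}
We first check that $\sum_{Q\in\cC,\,5Q\subset5R}a_Q\lesssim\sigma(5R)$ whenever $a_R\ne0$. In case (ii), each such $Q$ lies in a neighbor of $R$ that belongs to $\cC$, and $W_R=\sigma(5R)$. In case (i), let $Q_i$ be the maximal cubes in the sum. Then $5Q_i\subset5R$ and $5\wh{Q_i}\not\subset5R$. So every point of $3Q_i$ is at distance $\approx\ell(Q_i)$ from the complement of $5R$, and the cubes $3Q_i\subset5R$ have bounded overlap.

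Let $S\in\cG_j$ and put $f_\cC=\one_{5S}(\E_jf-u_S)+\sum_P\Delta_Pf$. The sum is over those $P\in\cG$ for which $P\subset5Q$ and $\ell(P)=\ell(Q)$ for some $Q\in\cC$. This family contains the ancestors of its members up to generation $j$. Hence $\langle f_\cC\rangle_{5Q}=u_Q-u_S$ for $Q\in\cC$ with $\sigma(5Q)>0$. By orthogonality, $\|f_\cC\|^2\le2\sum_{Q\in\cC}s_Q^2$.

The cubes $5Q$, $Q\in\cG$, split into $5^n$ families, in each of which any two cubes are nested or disjoint. This is the three lattice argument of \cite{LeNa}: sort each generation by position modulo $5$, and use that $2$ is invertible modulo $5$. Apply the dyadic Carleson embedding theorem to $f_\cC$ in each family.
\end{proof}

Put $u^*_Q=u_{Q^*}$, and for $\cC\subset\cT_0$ put
\[
\cE(\cC)=\sum_{Q\in\cC}\big(s_Q^2+W_Q|u^*_Q-u^*_{\wh Q}|^2\big).
\]
The additivity of $\cE$ will allow us to cut $\cT_0$ into trees freely.

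\begin{lemma}\label{emb2}
We have $\cE(\cT_0)\lesssim\sum_{Q\in\cT_0}s_Q^2$. If $a$ is $W$-Carleson on a tree $\cC$ with top $S$, then
\[
\sum_{Q\in\cC}a_Q\big(|u^*_Q-u^*_{\wh S}|^2+|u^*_{\wh Q}-u^*_{\wh S}|^2\big)\lesssim\cE(\cC).
\]
\end{lemma}

\begin{proof}
The difference $u_Q^*-u^*_{\wh Q}$ vanishes unless $Q$ is dominant. For dominant $S$, consider the tree made of $S$ and all $Q\ne Q_0$ with $(\wh Q)^*=S$. For $Q\subsetneq R$ in this tree, \eqref{dom} gives $W_Q\le(2\ell(Q)/\ell(R))^MW_R$. So the sequence $W$ itself is $W$-Carleson there. Apply Lemma \ref{emb}(ii) to its restriction to dominant cubes. Each cube lies in at most two of these trees, and the first assertion follows.

For the second, let $Q_i$ be the maximal dominant cubes of $\cC$. If $Q\in\cC$ lies in no $Q_i$, then $u_Q^*=u^*_{\wh S}$. If $Q\subset Q_i$, then
\[
u_Q^*-u^*_{\wh S}=(u_{Q^*}-u_{Q_i})+(u^*_{Q_i}-u^*_{\wh{Q_i}}).
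\]
For the first summand, move each mass $a_Q$ to $Q^*$. This preserves the Carleson condition on the tree $\{Q\in\cC:Q\subset Q_i\}$, so Lemma \ref{emb}(ii) applies. For the second summand use $\sum_{Q\subset Q_i}a_Q\lesssim W_{Q_i}$. Finally, since $a_Q\lesssim W_Q$, replacing $u^*_Q$ by $u^*_{\wh Q}$ costs at most $C\cE(\cC)$.
\end{proof}

\subsection{Reduction to polynomial increments}

If $\ell(Q)|\nabla\psi_Q|\le m_Q$ on $Q$, then
\begin{equation}\label{bessel}
\Big\|\sum_Q\Pi_Q\psi_Q\Big\|^2\lesssim\sum_Qm_Q^2\,\omega^\circ(Q).
\end{equation}
Indeed, $\Pi_Q\psi_Q=\sum_{i\ge0}\sum_{J:J^{(i)}=Q}\Delta_J\psi_Q$ with $\|\Delta_J\psi_Q\|^2\lesssim4^{-i}m_Q^2\omega^\circ(J)$, and for fixed $i$ all the terms are orthogonal.

For $Q\ne Q_0$ put $\tau_Q=T\one_{3\wh Q\setminus3Q}$ and $t_Q=\sigma(3\wh Q\setminus3Q)\,\ell(Q)^{-d}$. Then
\begin{equation}\label{incr}
\Pi_Q\beta_{\wh Q}-\beta_Q=\Pi_Q\tau_Q,\qquad\ell(Q)^m|\nabla^m\tau_Q|\lesssim t_Q\ \text{ on }Q\quad(m\le M+1).
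\end{equation}
We claim that
\begin{equation}\label{light}
t_Q^2\,\omega(Q)\lesssim4^{-k(\wh Q)}\sigma(3\wh Q).
\end{equation}
Put $P=\wh Q$ and $k=k(P)$. If $k=0$, this follows from \eqref{Ause}. If $k\ge1$, then $\sigma(5P)\le2^{-kM}\sigma(5P^*)\le\frac12\sigma(5P^*)$. Since $M\ge2d+2$, \eqref{Ause} gives
\[
\sigma(5P)\omega(P)\le2^{1-kM}\sigma(5P^*\setminus5P)\,\omega(P)\lesssim4^{-k}\ell(P)^{2d},
\]
and \eqref{light} follows.

\emph{We first replace $u$ by $u^*$.} We have $u_{Q_0}=u^*_{Q_0}$, and $\beta_Q=0$ for $Q\in\cG_{j_0}$. So summation by parts and \eqref{incr} give
\[
\Phi_{\cT_0}(u-u^*,\beta)=\sum_{Q\in\cT_0}(u_Q-u_{Q^*})\Big(\Delta_Q\beta_Q+\sum_{P\in\cT_0,\ \wh P=Q}\Pi_P\tau_P\Big).
\]
By orthogonality, \eqref{bessel} and \eqref{light}, its squared norm is $\lesssim\sum_Qa_Q|u_Q-u_{Q^*}|^2$, where
\[
a_Q=\|\Delta_Q\beta_Q\|^2+4^{-k(Q)}\sigma(3Q).
\]
Fix a dominant $S$. We check condition (i) of Lemma \ref{emb} on the tree $\cC=\{Q:Q^*=S\}$. For the second part of $a_Q$ it holds because each value of $k(Q)$ is a single generation. For $Q\subset R$ in $\cC$, \eqref{incr} gives
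\[
\Delta_Q\beta_Q=\Delta_Q\Big(\beta_R-\sum_{P\in\cC,\ P\subsetneq R}\Pi_P\tau_P\Big),
\]
since $\Delta_Q\Pi_P=0$ unless $Q\subset P$. The function in parentheses does not depend on $Q$. Its squared norm is $\lesssim\sigma(3R)$ by \eqref{bessel} and \eqref{light}. So (i) holds, and summing over $S$ we get $\|\Phi_{\cT_0}(u-u^*,\beta)\|^2\lesssim\sum_{Q\in\cT_0}s_Q^2$.

\emph{We next modify $\beta$.} Let $\pi_Q$ be the Taylor polynomial of degree $M$, at $c_Q$, of $G_Q=\sum_{Q\subset P\subsetneq Q_0}\tau_P$. Put $\rho_Q=G_Q-\pi_Q$. By \eqref{incr} and the definition of $W_Q$, we have on $Q$
\[
\ell(Q)|\nabla\rho_Q|\lesssim\sum_{Q\subset P\subsetneq Q_0}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{M+1}t_P\lesssim\frac{W_Q}{\ell(Q)^d}.
\]
By \eqref{Ww}, $(W_Q\ell(Q)^{-d})^2w_Q\lesssim W_Q$. Put $b_Q=\beta_Q+\Pi_Q\rho_Q$. Then \eqref{bessel} gives
\[
\|b_Q\|^2\lesssim W_Q,\qquad\|\Phi_{\cT_0}(u^*,b-\beta)\|^2\lesssim\cE(\cT_0).
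\]
For $Q\ne Q_0$, the polynomial $q_Q=\pi_Q-\pi_{\wh Q}$ equals $\tau_Q+\rho_{\wh Q}-\rho_Q$. Therefore
\[
\Pi_Qb_{\wh Q}-b_Q=\Pi_Qq_Q,\qquad\big(\ell(Q)\sup_Q|\nabla q_Q|\big)^2w_Q\lesssim W_Q .
\]
By Lemma \ref{emb2}, the goal \eqref{goal} is now reduced to $\|\Phi_{\cT_0}(u^*,b)\|^2\lesssim\cE(\cT_0)$. This is a case of Proposition \ref{ind} below. Take $\cP$ to be the polynomials of degree at most $M$ modulo constants, with $\|q\|_Q=\ell(Q)\sup_Q|\nabla q|$ and $\iota q=\Pi_{Q_0}q$. Then (H1) follows from the equivalence of norms on $\cP$, (H2) follows from \eqref{bessel}, and we have just checked (H3).

\subsection{Induction on the dimension of the space of increments}

From now on we write $\Phi_\cC(b)=\Phi_\cC(u^*,b)$.

\begin{proposition}\label{ind}
Let $\cT\subset\cT_0$ be a tree. Let $\cP$ be a finite dimensional real vector space with norms $\|\cdot\|_Q$, $Q\in\cT$, and let $\iota:\cP\to L^2(\omega)$ be linear. Let $b_Q=\Pi_Qb_Q$ and $q_Q\in\cP$. Suppose that for some $C_0\ge2$, whenever the cubes involved lie in $\cT$,
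\begin{itemize}
\item[(H1)] $C_0^{-1}\|q\|_{\wh Q}\le\|q\|_Q\le\frac12\|q\|_{\wh Q}$, and $\|q\|_{Q'}\le C_0\|q\|_Q$ for neighbors $Q,Q'$;
\item[(H2)] $\|\Pi_Q\iota q\|^2\le C_0\|q\|_Q^2\,w_Q$;
\item[(H3)] $\|b_Q\|^2\le C_0W_Q$, \ $\Pi_Qb_{\wh Q}-b_Q=\Pi_Q\iota q_Q$, \ and \ $\|q_Q\|_Q^2\,w_Q\le C_0W_Q$.
\end{itemize}
Then $\|\Phi_\cT(b)\|^2\lesssim\cE(\cT)$, with a constant that also depends on $C_0$ and $\dim\cP$.
\end{proposition}

The idea is this. As long as a vector $p\in\cP$ keeps a fixed share of its $L^2(\omega)$ energy while we descend the tree, it must be nearly invisible to $\omega$, and we can pass to the quotient by $p$. Once every vector has lost most of its energy, we gain almost orthogonality.

\begin{proof}
We use induction on $\dim\cP$. Put $V_Q=\Pi_Q\iota\cP$, and let $\mathsf P_Q$ be the orthogonal projection onto $V_Q$. For $\cC\subset\cT$ put
\[
\Psi_\cC=\sum_{Q\in\cC}(u^*_Q-u^*_{\wh Q})\mathsf P_Qb_Q .
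\]

\emph{Step 1: the part orthogonal to $\iota\cP$.} The range of $\Pi_Q^\perp=\Pi_Q-\mathsf P_Q$ consists of the functions in the range of $\Pi_Q$ that are orthogonal to $\iota\cP$. These ranges increase with $Q$, and they are orthogonal for disjoint cubes. Let $\cC\subset\cT$ be a tree with top $S$. By (H3), $\Pi_Q^\perp b_Q=\Pi^\perp_Qb_S$ for $Q\in\cC$. The operators $D_J^\perp=\Pi_J^\perp-\sum_{P\in\cC,\wh P=J}\Pi_P^\perp$, $J\in\cC$, are mutually orthogonal projections, and
\[
\Phi_\cC(b)-\Psi_\cC=\sum_{J\in\cC}(u_J^*-u^*_{\wh S})D^\perp_Jb_S,\qquad\sum_{J\in\cC,\,J\subset R}\|D^\perp_Jb_S\|^2=\|\Pi_R^\perp b_R\|^2\lesssim W_R .
\]
By Lemma \ref{emb2},
\begin{equation}\label{perp}
\|\Phi_\cC(b)-\Psi_\cC\|^2\lesssim\cE(\cC).
\end{equation}
This settles the case $\dim\cP=0$. Assume now that $\dim\cP\ge1$.

\emph{Step 2: a stopping time for one vector.} Fix $S\in\cT$ and $p\in\cP$ with $\|\Pi_S\iota p\|=1$. In this step all cubes are subcubes of $S$ in $\cT$. Put
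\[
\mu(Q)=\|\Pi_Q\iota p\|^2,\qquad\nu(Q)=\|p\|_Q^2\,w_Q,\qquad e_Q=\mu(Q)/\nu(Q).
\]
If the $Q_i\subset Q$ are disjoint, then $\sum_i\mu(Q_i)\le\mu(Q)$. By (H1) and \eqref{Ww}, $\sum_{Q\subset R}\nu(Q)\lesssim\nu(R)$, and $\nu$ takes comparable values on neighbors. Also $e_Q\le C_0$ and $e_Q\le2^MC_0^2e_{\wh Q}$. Fix $0<\theta\le1/2$ with $(2^MC_0^2)^{2\theta}\le2$, and put $\alpha_Q=e_Q^\theta$. Then
\begin{equation}\label{alpha}
e_Q\lesssim\alpha_Q^2\lesssim1,\qquad\alpha_Q\le\sqrt2\,\alpha_{\wh Q}.
\end{equation}
Consider the cubes $Q$ with $2^{-i-1}<e_Q\le2^{-i}$, and let $R$ range over the maximal ones. Then
\[
\sum_Q\mu(Q)\le2^{-i}\sum_Q\nu(Q)\lesssim2^{-i}\sum_R\nu(R)\lesssim\sum_R\mu(R)\le1 .
\]
Multiplying by $2^{-i\theta}$ and summing over $i\ge-C$, we obtain $\sum_{Q\subset S}\alpha_Q\mu(Q)\lesssim1$.

Let $\wt\alpha_Q$ be the maximum of $\alpha_{Q'}$ over the neighbors $Q'$ of $Q$, including $Q$ itself. If it is attained at $Q'$, then $e_Q\le e_{Q'}$, and so $\mu(Q)\lesssim\mu(Q')$. Thus $\sum_{Q\subset S}\wt\alpha_Q\mu(Q)\lesssim1$ as well. Define
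\[
\cC(S,p)=\Big\{Q\subset S:\sum_{Q\subset R\subset S}\wt\alpha_R\le L\Big\}.
\]
Fix the constant $L$ so large that $\cC(S,p)$ contains $S$, and hence is a tree, and that for all disjoint cubes $Q_i\notin\cC(S,p)$,
\begin{equation}\label{decay}
\sum_i\mu(Q_i)\le\frac1L\sum_{R\subset S}\wt\alpha_R\,\mu(R)\le\frac1{4\dim\cP}.
\end{equation}
We also have
\begin{equation}\label{overlap}
\sum_{Q\in\cC(S,p)}\alpha_Q\one_{5Q}\le5^nL .
\end{equation}
To see this, fix $y$ and take a smallest $J\in\cC(S,p)$ with $y\in5J$. Every $Q\in\cC(S,p)$ with $y\in5Q$ is a neighbor of a cube between $J$ and $S$, and there are at most $5^n$ such $Q$ of each size.

\emph{Step 3: passing to the quotient.} We show that
\begin{equation}\label{quot}
\|\Phi_\cC(b)\|^2\lesssim\cE(\cC)\qquad\text{for every tree }\cC\subset\cC(S,p).
\end{equation}
Let $S_1$ be the top of $\cC$. In this step all sums are over cubes of $\cC$.

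First, $\alpha_QW_Q$ is $W$-Carleson on $\cC$. Indeed, for $Q\subset R$ let $Q^\sharp$ be the smaller of $Q^*$ and $R$. By \eqref{dom} and \eqref{alpha}, $\alpha_QW_Q\le(\ell(Q)/\ell(Q^\sharp))^{M-1/2}\alpha_{Q^\sharp}W_{Q^\sharp}$. Since $M-1/2>n$, and $Q^\sharp$ is either dominant or equal to $R$, \eqref{overlap} gives
\[
\sum_{Q\subset R}\alpha_QW_Q\lesssim W_R+\sum_{Q\subset R}\alpha_Q\,\sigma(5Q)\lesssim W_R .
\]

The projections $D_J=\Pi_J-\sum_{P\in\cC,\wh P=J}\Pi_P$ are mutually orthogonal, and $\Pi_Q=\sum_{J\subset Q}D_J$. For each $J\in\cC$ choose a linear functional $\xi_J$ on $\cP$ with $\xi_J(p)=1$ and $|\xi_J(q)|\le\|q\|_J/\|p\|_J$. Define
\[
\iota''q=\sum_J\xi_J(q)D_J\iota p,\qquad\iota'=\Pi_{S_1}\iota-\iota''.
\]
Then $\iota'p=0$. We have $\|D_J\iota p\|^2\le\mu(J)=e_J\|p\|_J^2w_J$. So (H1), \eqref{alpha} and \eqref{Ww} give
\begin{equation}\label{iota}
\|\Pi_Q\iota''q\|^2\le\sum_{J\subset Q}\|q\|_J^2\,e_Jw_J\lesssim\sum_{i\ge0}4^{-i}\|q\|_Q^2\,2^i\alpha_Q^2\,w_Q\lesssim\alpha_Q^2\|q\|_Q^2\,w_Q .
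\end{equation}
For $Q\ne S_1$ put $r_Q=\Pi_Q\iota''q_Q$. This function is supported in $Q$, and $\|r_Q\|^2\lesssim\alpha_Q^2W_Q$. Apply Cauchy-Schwarz pointwise with the weights $\alpha_Q$ and use \eqref{overlap}. For any scalars $z_Q$ this gives
\begin{equation}\label{rQ}
\Big\|\sum_{Q\neq S_1}z_Qr_Q\Big\|^2\lesssim\sum_{Q\neq S_1}z_Q^2\,\alpha_QW_Q .
\end{equation}
Put $b''_Q=\sum_{P\subsetneq Q}r_P$. Then $\Pi_Qb''_{\wh Q}-b''_Q=r_Q$, and $\|b''_Q\|^2\lesssim W_Q$ by \eqref{rQ}. Moreover
\[
\Phi_\cC(b'')=\sum_{P\ne S_1}(u^*_{\wh P}-u^*_{\wh{S_1}})\,r_P,
\]
so $\|\Phi_\cC(b'')\|^2\lesssim\cE(\cC)$ by \eqref{rQ} and Lemma \ref{emb2}.

The sequence $b'=b-b''$ satisfies $\|b'_Q\|^2\lesssim W_Q$ and $\Pi_Qb'_{\wh Q}-b'_Q=\Pi_Q\iota'q_Q$. The map $\iota'$ is defined on $\cP/\R p$. With the quotient norms, (H1)--(H3) hold on $\cC$ for $\iota'$ and $b'$, with a larger constant $C_0$; for (H2) use \eqref{iota}. The induction hypothesis gives $\|\Phi_\cC(b')\|^2\lesssim\cE(\cC)$, and \eqref{quot} follows.

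\emph{Step 4: summation.} For $S\in\cT$ choose $p_1,\dots,p_m\in\cP$ so that the $\Pi_S\iota p_i$ form an orthonormal basis of $V_S$. Put $\cC(S)=\{S\}\cup\bigcup_i\cC(S,p_i)$, which is a tree with top $S$. Each set $\cC(S,p_i)\setminus\bigcup_{i'<i}\cC(S,p_{i'})$ is a union of trees whose tops are disjoint cubes, so the corresponding functions $\Phi$ have disjoint supports. By \eqref{quot} and \eqref{perp},
\begin{equation}\label{corona}
\|\Psi_{\cC(S)}\|^2\lesssim\cE(\cC(S)).
\end{equation}
(If $V_S=\{0\}$, the left side is zero.) Call the maximal subcubes of $S$ in $\cT\setminus\cC(S)$ the \emph{successors} of $S$. Adding \eqref{decay} over $p_1,\dots,p_m$ and using Cauchy-Schwarz, we get
\begin{equation}\label{quarter}
\sum_{S'\text{ successor of }S}\|\Pi_{S'}h\|^2\le\tfrac14\|h\|^2,\qquad h\in V_S .
\end{equation}

Let $\mathcal S_0$ consist of the top of $\cT$, and let $\mathcal S_{k+1}$ consist of the successors of the cubes of $\mathcal S_k$. The trees $\cC(S)$, $S\in\bigcup_k\mathcal S_k$, partition $\cT$. Put $\Psi^k=\sum_{S\in\mathcal S_k}\Psi_{\cC(S)}$, a sum of functions with disjoint supports.

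A cube of $\cC(S)$ either contains a given successor $S'$ or is disjoint from it. Also $\Pi_{S'}V_Q=V_{S'}$ for $Q\supset S'$. Hence $\Pi_{S'}\Psi_{\cC(S)}\in V_{S'}$, and we may iterate \eqref{quarter}. For $k'>k$ this gives
\[
\sum_{S\in\mathcal S_{k'}}\|\Pi_S\Psi^k\|^2\le4^{1+k-k'}\|\Psi^k\|^2,\qquad\text{so}\qquad|\langle\Psi^k,\Psi^{k'}\rangle_\omega|\le2^{1+k-k'}\|\Psi^k\|\,\|\Psi^{k'}\|.
\]
Therefore $\|\Psi_\cT\|^2\lesssim\sum_k\|\Psi^k\|^2\lesssim\cE(\cT)$ by \eqref{corona}. Together with \eqref{perp} for $\cC=\cT$, this completes the induction.
\end{proof}

This proves \eqref{goal}, and with it Theorem \ref{T1}.

\section{Alpert wavelets}

For $\kappa\ge1$ let $\E_{Q;\kappa}$ be the orthogonal projection of $L^2(\sigma)$ onto the functions $\one_Qp$, where $p$ is a polynomial of degree less than $\kappa$. A weighted Alpert wavelet on $Q$ \cite{RaSaWi} is a unit vector in the range of $\sum_{\wh P=Q}\E_{P;\kappa}-\E_{Q;\kappa}$. Define $\mathfrak A_\kappa^{\cD,\glob}$ like $\fH^{\cD,\glob}$, using these wavelets. The next result extends \cite[Theorem 6]{AlLuSa}, which concerns $\mathbf R^{\lambda,n}$ with $\lambda\ne1$.

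\begin{theorem}
Let $T$ be a smooth Stein elliptic $\lambda$-fractional operator on $\R^n$, $0\le\lambda<n$. Let $\sigma,\omega$ be doubling, let $\cD$ be a dyadic grid, and let $\kappa\ge1$. Then
\[
\fN\approx\mathfrak A_\kappa^{\cD,\glob}(\sigma,\omega)+\mathfrak A_\kappa^{\cD,\glob}(\omega,\sigma),
\]
with constants that also depend on $\kappa$ and the doubling constants.
\end{theorem}

\begin{proof}
For doubling $\sigma$ one has $\|\E_{Q;\kappa}f\|_\infty\lesssim\langle|f|\rangle_Q$, see \cite[(4.7)]{Saw}. For $I\in\cD$ put $f_k=\E_{I^{(k)};\kappa}\one_I$. Then $f_0=\one_I$ and
\[
\|f_k\|^2=\int_If_k\,d\sigma\lesssim\frac{\sigma(I)^2}{\sigma(I^{(k)})}\lesssim2^{-\gamma k}\sigma(I).
\]
Each $f_k-f_{k+1}$ is a multiple of an Alpert wavelet on $I^{(k+1)}$. Summing over $k$ gives $\fT^{\cD,\glob}\lesssim\mathfrak A_\kappa^{\cD,\glob}$. Now apply \eqref{AT} and Theorem \ref{T1}. The reverse inequality is immediate.
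\end{proof}

\section{Concluding remarks}

For everywhere elliptic operators and arbitrary measures we have seen that Haar testing on all grids characterizes the two weight inequality, and that Haar testing on finitely many grids does not. What a single grid misses is exactly the tailed Muckenhoupt condition.

The Haar tests in Theorem \ref{main} can be localized. By Cauchy-Schwarz, $\|\one_{(3I)^c}Th_I\|\lesssim\cA$, so it is enough to integrate $|Th_I|^2$ over $3I$. When $n=1$, Lemma \ref{hardy} at the two endpoints of $I$ gives $\|\one_{I^c}Th_I\|\lesssim\cA$. Thus for the Hilbert transform, any pair of measures and any one grid,
\[
\fN\approx\fH^{\cD,\loc}(\sigma,\omega)+\fH^{\cD,\loc}(\omega,\sigma)+\cA .
\]

We have used $2n+3$ derivatives of the kernel and have not tried to minimize this number. We have also not treated Alpert testing for non-doubling measures, or exponents $p\ne2$, for which the results of \cite{LiSaShWi} suggest a quadratic form of Haar testing.

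\end{document}
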